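\documentclass{article}
\usepackage[scale=0.8]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{rems}[theor]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[2]{\medskip\noindent{\it Step~#1: #2.}}

\title{The Vlasov limit for the one-dimensional log gas and some Riesz gases}
\author{Claude}
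\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We derive the Vlasov equation from Newton's equations for the one-dimensional log gas, and for one-dimensional Riesz gases of exponent $s<1/8$, with independent initial data. There is no cutoff and no noise, the data are not monokinetic, and the force is not locally integrable. The result holds on any time interval on which the limiting solution is regular. The proof combines a modulated energy with velocity-dependent weights and a renormalization of the velocities by matching polynomials, which accounts exactly for binary collisions.

\bigskip
\section{Introduction}
Let $N$ particles move on the circle $\T=\R/\mathbb Z$ according to Newton's equations with mean-field coupling,
\begin{align}\label{eq:newton}
\partial_tx_i^t=v_i^t,\qquad \partial_tv_i^t=\frac1N\sum_{j:j\ne i}K(x_i^t-x_j^t),\qquad K:=-g',\qquad i=1,\ldots,N.
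\end{align}
The interactions that we have in mind are the repulsive logarithmic and Riesz kernels
\begin{align}\label{eq:kernels}
g(x)=-\log|2\sin\pi x|,\qquad\text{and}\qquad g(x)=|2\sin \pi x|^{-s},\quad 0<s<1,
\end{align}
for which we refer to~\cite{Forrester,Lewin}. Conservation of energy keeps the particles apart, so~\eqref{eq:newton} defines a global volume-preserving flow on the set of configurations with distinct positions. We write $z_i=(x_i,v_i)\in\D:=\T\times\R$ and $Z=(z_1,\ldots,z_N)$. The initial states $z_i^0$ are drawn independently with a density $f^0$, and $F_N^t$ denotes the law of $Z^t$. The mean-field problem asks whether the empirical measure
\[\mu_N^t:=\frac1N\sum_{i=1}^N\delta_{z_i^t}\]
converges as $N\uparrow\infty$ to the solution of the Vlasov equation
\begin{align}\label{eq:vlasov}
\partial_tf+v\,\partial_xf+E\,\partial_vf=0,\qquad E^t:=-g\ast\partial_x\rho^t,\qquad \rho^t:=\int_\R f^t(\cdot,v)\,dv,
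\end{align}
with initial datum $f^0$.

For Lipschitz forces this is classical~\cite{Braun-Hepp,Dobrushin}. Consider forces of size $|x|^{-\alpha}$ in dimension $d$, without cutoff. The one-dimensional Coulomb force, which is bounded, is treated in~\cite{Hauray}, and general bounded forces in~\cite{Jabin-Wang}. Hauray and Jabin~\cite{Hauray-Jabin} obtained $\alpha<1$ in higher dimensions, and Bresch, Duerinckx and Jabin~\cite{BDJ} obtained all locally square-integrable forces, which in dimension one means $\alpha<1/2$.

Several recent works go beyond square-integrability. Duerinckx and Jabin treated the two-dimensional Coulomb force~\cite{DJ1}. In~\cite{DJ2} they proved the short-time convergence of the likelihood ratio $F_N^t/(f^t)^{\otimes N}$ for $d\ge2$ and a range of exponents below $(d+1)/2$, a value that they identify as critical for their method. Nam and Nguyen~\cite{Nam-Nguyen} reached all $\alpha<(d+1)/2$, $d\ge2$, in the presence of a vanishing noise. He and Lin~\cite{He-Lin} treated the critical case $d=3$, $\alpha=2$ on a short time interval. In all these results the force is locally integrable. The kernels~\eqref{eq:kernels} have $\alpha=1$ and $\alpha=1+s$, so their forces are not integrable and lie at or above the critical exponent. To our knowledge, the mean-field limit for Newtonian dynamics with such forces was known only for monokinetic data~\cite[Appendix]{Serfaty-20}.

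That last result rests on the modulated energy method, which was developed by Serfaty~\cite{Serfaty-17} for Ginzburg--Landau vortices, brought to Riesz particle systems by Duerinckx~\cite{Duerinckx-16}, and combined with relative entropy by Bresch, Jabin and Wang~\cite{BJW}. We show that in dimension one a modulated energy can also be used for data with a spread of velocities, provided that it is given suitable velocity-dependent weights. The reason is that a binary collision on a line merely exchanges two velocities, a fact long known in plasma physics to suppress collisional relaxation at first order~\cite{Eldridge-Feix,FCP}. Our main result says that an event which is unlikely for independent particles of law $f^t$ is also unlikely for the true dynamics.

\begin{theor}\label{th:main}
Let $0<s<1/8$. Let $g\in C^2(\T\setminus\{0\})$ be even and nonincreasing on some interval $(0,r_0)$, with $g(x)\to+\infty$ as $x\to0$, and
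\begin{align}\label{eq:asg}
|g(x)|+|x||g'(x)|\le C|x|^{-s}.
\end{align}
This includes the logarithmic kernel, and the Riesz kernels with $s<1/8$. Let $T<\infty$, and let $f$ be a smooth positive solution of~\eqref{eq:vlasov} on $[0,T]$ with unit mass. Assume that $\varphi:=-\log f$ satisfies, for some convex function $H:\R\to\R$,
\begin{align}\label{eq:asf}
\sup_{[0,T]\times\D}\Big(|\varphi-H(v)|+\sum_{n=2}^7|\partial_v^n\varphi|+\sum_{n=0}^6|\partial_x\partial_v^n\varphi|\Big)<\infty,
\end{align}
and let $F_N^0=(f^0)^{\otimes N}$. Then there exist $C,\theta>0$ such that, for all $N\ge1$, $t\in[0,T]$ and Borel sets $B\subset\D^N$,
\begin{align}\label{eq:main}
F_N^t(B)\le C\Big((f^t)^{\otimes N}(B)+\frac1N\Big)^\theta.
\end{align}
In particular, for all measurable $\xi:\D\to[-1,1]$ and $y\ge0$,
\begin{align}\label{eq:rate}
\Pb\Big[\Big|\int_\D\xi\,d(\mu_N^t-f^t)\Big|\ge\frac y{\sqrt N}\Big]\le C\big(e^{-\theta y^2/2}+N^{-\theta}\big),
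\end{align}
and the marginals $F^t_{N,m}$ of order $1\le m\le N$ satisfy
\begin{align}\label{eq:chaos}
\|F_{N,m}^t-(f^t)^{\otimes m}\|_{\Ld^1}\le C\big(\sqrt{m/N}+N^{-\theta}\big).
\end{align}
\end{theor}

\begin{rems}$ $
\begin{enumerate}[(a)]
\item No smallness of $T$ and no stability property of $f$ is required. Assumption~\eqref{eq:asf} holds whenever $\log f^0+\frac\beta2v^2$ is bounded with all its derivatives for some $\beta>0$, and the potential $V=g\ast\rho$ is smooth on $[0,T]\times\T$. Indeed, $\varphi$ is constant along characteristics, the quantity $\frac12v^2+V$ has derivative $\partial_tV$ along them, and the characteristic flow has bounded derivatives. For the log gas, $E$ is a multiple of the Hilbert transform of $\rho$, and local smooth solutions are provided by standard Sobolev energy estimates. See~\cite{Choi-Jeong} for the local theory with more singular kernels in the whole space.
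\item The scale $N^{-1/2}$ in~\eqref{eq:rate} is optimal, already at time $0$. By the Cauchy--Schwarz inequality, the theorem extends to exchangeable initial laws whose density with respect to $(f^0)^{\otimes N}$ is bounded in $\Ld^2((f^0)^{\otimes N})$ uniformly in $N$.
\item The theorem settles the logarithmic case for such data, but covers only part of the Riesz range, and we do not expect $1/8$ to be sharp. Heuristically, velocities are redistributed when three particles meet at distance $N^{-1/s}$, which happens to a given particle at rate $N^{2-1/s}$. This suggests that the Vlasov limit holds exactly for $s<1/2$. We prove nothing for $s\ge1/8$.
\end{enumerate}
\end{rems}

\medskip
\noindent{\bf Notation.}
For $x\in\T$, $|x|$ is the distance to $0$. We set $x_{ij}=x_i-x_j$, and $u_{ij}=u(x_{ij})$ for a function $u$ on $\T$. For a function $\psi$ on $\D$, we set $\psi_i=\psi(x_i,\cdot)$. The divided difference of a function $\psi$ of one variable is written $\psi[u_0,\ldots,u_n]$, and is bounded by $\|\psi^{(n)}\|_{\Ld^\infty}/n!$. The symbols $\wedge$ and $\vee$ stand for minimum and maximum. Constants in $\lesssim$ may depend on $g,s,f,T$ and on the fixed parameters $p,r,n_0$ introduced below, but not on $N$ or $t$. We write $\Pb^t$ and $\E^t$ for probability and expectation under the \emph{product} law $(f^t)^{\otimes N}$. Time superscripts are often omitted, and we always assume that $N$ is large, since the theorem is trivial for bounded $N$.

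\section{Proof of Theorem~\ref{th:main}}

\subsection{Strategy of the proof}
By Liouville's theorem, the logarithm of $F_N/f^{\otimes N}$ varies along a trajectory as $\sum_i\varphi(z_i)$ does. The singular part of the derivative of this sum is
\[\frac1{2N}\sum_{i\ne j}K_{ij}\big(\partial_v\varphi(z_i)-\partial_v\varphi(z_j)\big).\]
When $x_i$ and $x_j$ are close, the bracket is nearly a bounded multiple of $v_i-v_j$, and $K_{ij}(v_i-v_j)=-\partial_tg_{ij}$. The singular part can thus be cancelled by adding a modulated energy with a weight depending on the two velocities. We shall perform two steps of this normal form procedure.

This is an expansion in powers of $g/N$. It breaks down during collisions, where $g/N$ is of order one, and there are of order $N^2$ collisions per unit time. We therefore split the kernel at a small scale $\delta$, using the truncation of~\cite{Petrache-Serfaty,Duerinckx-16}:
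\[g^<:=(g-g(\delta))\one_{|x|<\delta}\ge0,\qquad g^>:=g-g^<,\qquad K^<:=K\one_{|x|<\delta},\qquad K^>:=K\one_{|x|>\delta}.\]
The part $g^<$ is absorbed, without expansion, by replacing each velocity by a probability measure (Section~\ref{sec:dress}). The modulated energy only has to deal with $g^>$ (Section~\ref{sec:mod}). It will be important that $g^<K^>=0$. We fix
\[\delta:=N^{-4/3},\qquad\sigma:=\tfrac13(1-8s)>0,\qquad k(x):=|x|^{-1-s}\one_{|x|>\delta},\]
and we record that $\|k\|_{\Ld^1}\lesssim\delta^{-s}$, $\|k\|_{\Ld^2}\lesssim\delta^{-1/2-s}$, $\|g^<\|_{\Ld^1}\lesssim\delta^{1-s}$, and
\begin{align}\label{eq:scales}
N\delta=N^{-1/3},\qquad\delta^{-s}\le N^{1/6},\qquad N\delta^{1-2s}=N^{-1}\delta^{-1/2-2s}=N^{-\sigma},\qquad N^{-1/2}\delta^{-3s}\le N^{-\sigma}.
\end{align}
Note also that~\eqref{eq:asf} and the unit mass of $f$ imply $f+|\partial_xf|\lesssim e^{-c|v|}$ for some $c>0$, and $|\partial_v\varphi|\lesssim1+|v|$. In particular, $\rho$ is Lipschitz and $E$ is bounded.

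The outcome of the construction is the following approximate solution of Liouville's equation. The idea of comparing $F_N$ with an explicit density, whose defect is estimated in $\Ld^1$ under the product law, is taken from Duerinckx and Jabin~\cite{DJ2}. Our density is different from theirs, and we allow a defect $Q$ of order one.

\begin{prop}[Approximate solution]\label{prop:G}
There exist $c>0$ and functions $G>0$, $Q$, $\Rc$ of $(t,Z)$ with the following properties. Along almost every trajectory, $\log G^t(Z^t)$ is absolutely continuous, and
\begin{align}\label{eq:dG}
-\frac d{dt}\log G^t(Z^t)=Q^t(Z^t)+\Rc^t(Z^t).
\end{align}
Moreover, setting $w^t:=G^t/(f^t)^{\otimes N}$, we have for all $t\in[0,T]$ and $y\ge0$,
\begin{gather}
\int_{\D^N} (|Q^t|-y)_+\,G^t\lesssim e^{-cy}+N^{-c},\qquad \int_{\D^N}|\Rc^t|\,G^t\lesssim N^{-c},\label{eq:G1}\\
\E^t[(w^t)^2]\lesssim1,\qquad\Pb^0[w^0<e^{-y}]\lesssim e^{-2y}+N^{-c}.\label{eq:G2}
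\end{gather}
\end{prop}

This is proven in Section~\ref{sec:G}, and the theorem is deduced from it in Section~\ref{sec:gronwall}.

\subsection{Dressed velocities}\label{sec:dress}
For a configuration with distinct positions, set
\[a_{ij}:=\frac1Ng^<_{ij},\qquad\kappa_{ij}:=\frac1NK^<_{ij}\quad(i\ne j),\qquad a_{ii}=\kappa_{ii}=0,\qquad A_i:=\sum_ja_{ij}.\]
We call \emph{clusters} the connected components of the graph on $[N]=\{1,\ldots,N\}$ whose edges are the pairs with $|x_{ij}|<\delta$. We write $i\sim j$ if $i\ne j$ belong to the same cluster, and $n_*$ for the size of the largest cluster. For $S\subset[N]$, consider the matching polynomial
\[P_S(\lambda):=\sum_{\mathfrak m}\ \prod_{\{i,j\}\in\mathfrak m}(-a_{ij})\prod_{l\in S\text{ not covered by }\mathfrak m}(\lambda-v_l),\]
where $\mathfrak m$ runs over all families of disjoint pairs in $S$. For two particles it equals $(\lambda-v_1)(\lambda-v_2)-a_{12}$, which is conserved by the two-body dynamics with potential $g^<$. For the inverse-square potential, the same formula is known to generate the integrals of the Calogero--Moser system~\cite{Sawada-Kotera,Wojciechowski}. Here it is conserved only up to three-body terms. The next lemma goes back to Heilmann and Lieb~\cite{Heilmann-Lieb}, and it uses the repulsivity $a_{ij}\ge0$.

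\begin{lem}\label{lem:HL}
For $i\in S$, there is a finitely supported probability measure $\nu_i^S$ on $\R$, with mean $v_i$ and variance $\sum_{j\in S}a_{ij}$, such that
\[\frac{P_{S\setminus i}(\lambda)}{P_S(\lambda)}=\int_\R\frac{d\nu_i^S(u)}{\lambda-u}.\]
\end{lem}

\begin{proof}
Sorting the matchings according to the partner of $i$ gives
\begin{align}\label{eq:rec}
P_S=(\lambda-v_i)P_{S\setminus i}-\sum_{j\in S\setminus i}a_{ij}P_{S\setminus\{i,j\}}.
\end{align}
By induction on $|S|$, it follows that $P_S(\lambda)\ne0$ and $\operatorname{Im}(P_S/P_{S\setminus i})\ge\operatorname{Im}\lambda$ whenever $\operatorname{Im}\lambda>0$. Hence the real rational function $P_{S\setminus i}/P_S$ has only simple real poles, with positive residues. By~\eqref{eq:rec}, its expansion at infinity is $\lambda^{-1}+v_i\lambda^{-2}+(v_i^2+\sum_{j\in S}a_{ij})\lambda^{-3}+O(\lambda^{-4})$.
\end{proof}

We set $\nu_i:=\nu_i^{[N]}$, and we define the \emph{dressed empirical measure}
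\[\tilde\mu_N:=\frac1N\sum_{i=1}^N\delta_{x_i}\otimes\nu_i.\]
It has the same spatial marginal $\rho_N$ as $\mu_N$, and Taylor's formula gives
\begin{align}\label{eq:taylor}
\Big|\int_\R\psi\,d\nu_i-\psi(v_i)\Big|\le\big(A_i\|\psi''\|_{\Ld^\infty}\big)\wedge\big(2\|\psi\|_{\Ld^\infty}\big).
\end{align}
The three-body terms are expressed through the symmetric kernel
\[W[u](x_1,x_2,x_3):=-\sum_{(i,j,l)}u'_{ij}\,u_{il},\]
where $u$ is even and the sum runs over the permutations of $(1,2,3)$. It is less singular than its individual terms.

\begin{lem}\label{lem:W}
Let $u$ be even, supported in $\{|x|\le1/8\}$, and locally Lipschitz away from $0$, with $|u|+|x||u'|\lesssim|x|^{-s}$. If $d_-$ and $d_+$ are the smallest and the largest distance between $x_1,x_2,x_3$, then $|W[u]|\lesssim d_-^{-s}d_+^{-1-s}$.
\end{lem}

\begin{proof}
We may assume that the points lie in an arc of length $1/4$, since otherwise $W[u]=0$. Write $W[u]=-\sum_{\{i,j\}}u'_{ij}(u_{il}-u_{jl})$. For the closest pair, the segment $[x_i,x_j]$ is at distance at least $d_+/2$ from $x_l$, so $|u_{il}-u_{jl}|\lesssim d_-d_+^{-1-s}$, while $|u'_{ij}|\lesssim d_-^{-1-s}$. For the other two pairs, $|u'_{ij}|\lesssim d_+^{-1-s}$ and $|u_{il}|+|u_{jl}|\lesssim d_-^{-s}$.
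\end{proof}

By Fubini's and Liouville's theorems, for almost every trajectory the closed set of times at which some $|x_{ij}|$ equals $\delta$ is negligible. We only consider such trajectories, and all time derivatives are taken outside this set.

\begin{lem}[Dressed Vlasov equation]\label{lem:dress}
Along a trajectory, the measures $\nu_i^t$ have bounded supports and are Lipschitz in $t\in[0,T]$ as linear forms on $C^3$. For a test function $\psi$ on $\D$, which need only be smooth for $x$ near the points $x_i^t$, we have
\[N\frac d{dt}\int_\D\psi\,d\tilde\mu_N=N\int_\D\big(v\,\partial_x\psi+(K^>\ast\rho_N)\,\partial_v\psi\big)d\tilde\mu_N+\Err(\psi),\]
where $\Err$ is a linear form depending only on the current configuration. With $U_j:=K^>\ast\rho_N(x_j)$, it satisfies
\begin{align}\label{eq:Err}
|\Err(\psi)|&\lesssim\sum_iA_i\|\partial_x\partial_v\psi(x_i,\cdot)\|_{\Ld^\infty}+\sum_{i\sim j}\big(|\kappa_{ij}|+|U_j|\big)\|\psi_i'-\psi_j'\|_{\Ld^\infty}\\
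&\qquad+\frac{n_*}{N^2}\|\partial_v^3\psi\|_{\Ld^\infty}\sum_{I\subset[N],\,|I|=3}|W[g^<](x_I)|.\nonumber
\end{align}
\end{lem}

\begin{proof}
\step1{Evolution of the polynomials}
We have $\partial_tv_i=U_i+\sum_j\kappa_{ij}$ and $\partial_ta_{ij}=-\kappa_{ij}(v_i-v_j)$. For $i,j\in S$ we also have $\partial_{v_i}P_S=-P_{S\setminus i}$ and $\partial_{a_{ij}}P_S=-P_{S\setminus\{i,j\}}$. As $\kappa$ is antisymmetric, we get
\[\partial_tP_S=-\sum_{i\in S}\Big(U_i+\sum_{j\notin S}\kappa_{ij}\Big)P_{S\setminus i}-\sum_{\{i,j\}\subset S}\kappa_{ij}\Big(P_{S\setminus i}-P_{S\setminus j}-(v_i-v_j)P_{S\setminus\{i,j\}}\Big).\]
By~\eqref{eq:rec}, the last bracket equals $\sum_{l\in S\setminus\{i,j\}}(a_{il}-a_{jl})P_{S\setminus\{i,j,l\}}$. Setting $\omega_I:=N^{-2}W[g^<](x_I)$, this yields
\[\partial_tP_S=-\sum_{i\in S}\Big(U_i+\sum_{j\notin S}\kappa_{ij}\Big)P_{S\setminus i}-\sum_{I\subset S,\,|I|=3}\omega_IP_{S\setminus I}.\]
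Now let $R_S:=P_{[N]\setminus S}/P_{[N]}$, so that $R_i$ is the Stieltjes transform of $\nu_i$, and
\begin{align}\label{eq:dR}
\partial_{v_i}R_S=R_iR_S-\one_{i\notin S}R_{S\cup i}.
\end{align}
Applying the above with $S=[N]$ and with $S=[N]\setminus i$, we obtain
\begin{align}\label{eq:dtR}
\partial_tR_i=\sum_{j:j\ne i}\kappa_{ij}R_{\{i,j\}}+\sum_jU_j\,\partial_{v_i}R_j+\sum_{|I|=3}\omega_I\,\partial_{v_i}R_I.
\end{align}

\step2{Testing}
For a rational function $R$ with real poles, let $\langle R,\psi\rangle$ be the sum of the residues of $R\psi$, computed from the Taylor expansions of $\psi$ at the poles. Then $\langle R_i,\psi\rangle=\int\psi\,d\nu_i$ and $\langle-\partial_\lambda R,\psi\rangle=\langle R,\psi'\rangle$. If $R$ is a product of $n+1$ Stieltjes transforms of finitely supported probability measures, then $\langle R,\psi\rangle$ is an average of divided differences of order $n$, whence
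\begin{align}\label{eq:pairing}
|\langle R,\psi\rangle|\le\|\psi^{(n)}\|_{\Ld^\infty}.
\end{align}
By Lemma~\ref{lem:HL} and telescoping, $R_S$ is such a product with $|S|$ factors. All the poles stay bounded along the trajectory, since the monic polynomials $P_S$ have bounded coefficients. For polynomial $\psi$, contour integration gives $\partial_t\langle R_i,\psi\rangle=\langle\partial_tR_i,\psi\rangle$. By~\eqref{eq:dR}--\eqref{eq:pairing}, this extends to $\psi\in C^3$ and gives the stated Lipschitz property.

We test~\eqref{eq:dtR} with $\psi_i$ and sum over $i$. Since $\sum_i\partial_{v_i}R_j=-\partial_\lambda R_j$, we find the claimed equation, with
\begin{align*}
\Err(\psi)&=\sum_i\int_\R(v_i-u)\,\partial_x\psi(x_i,u)\,d\nu_i(u)+\sum_{i<j}\kappa_{ij}\langle R_{\{i,j\}},\psi_i-\psi_j\rangle\\
&\qquad+\sum_{i\ne j}U_j\langle\partial_{v_i}R_j,\psi_i-\psi_j\rangle+\sum_{|I|=3}\omega_I\sum_i\langle\partial_{v_i}R_I,\psi_i\rangle.
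\end{align*}
The first sum is estimated using the mean and the variance of $\nu_i$. The polynomials factorize over clusters, so $\partial_{v_i}R_S=0$ if $S$ is contained in a cluster to which $i$ does not belong. Also, $\omega_I=0$ unless $I$ is contained in a cluster. The bound~\eqref{eq:Err} now follows from~\eqref{eq:dR} and~\eqref{eq:pairing}.
\end{proof}

\subsection{The weighted modulated energy}\label{sec:mod}
Let $0<r\le1/8$ be a constant, to be chosen in Section~\ref{sec:G}. Let $0\le\chi\le1$ be an even smooth function, equal to $1$ for $|x|\le r/2$ and to $0$ for $|x|\ge r$. Set
\[\gamma:=\chi g^>,\qquad J:=K^>+\gamma'=-((1-\chi)g)'.\]
Then $|\gamma|\lesssim(|x|\vee\delta)^{-s}$, $|\gamma'|+|J|\lesssim k$, and $|J|\lesssim1$. With $\varphi_i=\varphi^t(x_i,\cdot)$, define the weights
\begin{gather*}
\mathsf b(z_1,z_2):=\sum_{i=1}^2\partial_{v_i}\big(\varphi_i[v_1,v_2]\big),\\
\mathsf c(z_1,z_2,z_3):=\sum_{i=1}^3\partial_{v_i}\big(\varphi_i[v_1,v_1,v_2,v_3]\big),\qquad
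\mathsf e(z_1,z_2,z_3):=\sum_{i=1}^3\partial_{v_i}\big(\varphi_i[v_1,v_2,v_3]\big).
\end{gather*}
Here $\mathsf b$ and $\mathsf e$ are symmetric, and $\mathsf c$ is symmetric in $(z_2,z_3)$. For a signed measure $h$ on $\D$, our modulated energy is
\begin{align}\label{eq:defE}
\Ec^t(h):=\frac12\int_{\D^2}\gamma_{12}\,\mathsf b\,dh^{\otimes2}+\frac12\int_{\D^3}\gamma_{12}\gamma_{13}\,\mathsf c\,dh^{\otimes3}.
\end{align}
It will be applied to
\[\tilde h:=\tilde\mu_N-f,\qquad\text{and to}\qquad h:=\mu_N-f.\]
If $f$ is a Maxwellian with inverse temperature $\beta$, then $\mathsf b=\beta$ and $\mathsf c=0$, and we recover the usual modulated energy of the kernel $\gamma$.

We call \emph{tree kernel} a function of the form $\Theta(z_1,\ldots,z_n)\prod_{\{i,j\}}u^{\{i,j\}}(x_{ij})$, possibly integrated against $f$ in one of its variables, where:
\begin{itemize}
\item the product runs over the edges of a tree on $n\le4$ vertices;
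\item every edge function is $\gamma$, except at most one, which is $O(k)$;
\item the derivatives $\partial_{v_i}^2\Theta$ are $O(1)$.
\end{itemize}

\begin{lem}[Time derivative]\label{lem:normal}
Along a trajectory,
\begin{align}\label{eq:normal}
N\frac d{dt}\Big(\int_\D\varphi\,d\tilde\mu_N+\Ec(\tilde h)\Big)=N\sum_{n=2}^4\int_{\D^n}\Psi_n\,d\tilde h^{\otimes n}+\Err(\psi)-N\int_\D E^<\,\partial_v\psi\,d\tilde\mu_N.
\end{align}
Here $\psi:=\varphi+\Ec'(\tilde h)$, where $\Ec'$ is the first variation of $\Ec$, and $E^<:=-g^<\ast\partial_x\rho=O(\delta^{1-s})$. The deterministic kernels $\Psi_n$ are finite sums of tree kernels, and they satisfy
\begin{gather}
|\Psi_2|\lesssim(|x_{12}|\vee\delta)^{-2s}+|v_1|+|v_2|,\label{eq:Psi2}\\
\big|\Psi_3-\tfrac16W[\gamma]\,\mathsf e\big|\lesssim\delta^{-3s},\qquad|\Psi_4|\lesssim|\gamma_{12}\gamma_{13}|\sum_{i=1}^3k_{i4}.\label{eq:Psi34}
\end{gather}
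\end{lem}

\begin{proof}
\step1{Properties of the weights}
The recursion for divided differences gives
\[(v_1-v_2)\varphi_i[v_1,v_2]=\varphi_i(v_1)-\varphi_i(v_2),\qquad (v_1-v_3)\varphi_i[v_1,v_1,v_2,v_3]=\partial_{v_1}\big(\varphi_i[v_1,v_2]\big)-\varphi_i[v_1,v_2,v_3].\]
Applying $\partial_{v_i}$ and summing over $i$, we obtain
\begin{align}
(v_1-v_2)\,\mathsf b&=\varphi_1'(v_1)-\varphi_2'(v_2)-(\varphi_1-\varphi_2)[v_1,v_2],\label{eq:idb}\\
(v_1-v_3)\,\mathsf c&=\partial_{v_1}\mathsf b-\mathsf e-(\varphi_1-\varphi_3)[v_1,v_1,v_2,v_3].\label{eq:idc}
\end{align}
Let $L:=\partial_t+\sum_i(v_i\partial_{x_i}+E(x_i)\partial_{v_i})$, acting on any number of variables, so that $L\varphi=0$. The weights are linear combinations of divided differences of $\varphi_i$, of order $2$, $3$ or $4$, whose nodes include $v_i$. We have
\[(\partial_t+v_i\partial_{x_i})\varphi_i(u)=(v_i-u)(\partial_x\varphi)_i(u)-E(x_i)\varphi_i'(u),\]
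and the divided difference of $u\mapsto(v_i-u)\zeta(u)$ at the nodes $v_i,u_1,\ldots,u_n$ equals $-\zeta[u_1,\ldots,u_n]$. By~\eqref{eq:asf}, it follows that $L\mathsf b$ and $L\mathsf c$ are bounded together with two velocity derivatives. Likewise, $\mathsf b,\mathsf c,\mathsf e$ are bounded together with three velocity derivatives, and their first spatial derivatives are bounded together with two.

\step2{Differentiation}
Set $E_h:=K^>\ast(\rho_N-\rho)$, so that $K^>\ast\rho_N=E+E_h-E^<$. Lemma~\ref{lem:dress} and~\eqref{eq:vlasov} give, for a time-dependent test function $\zeta$,
\[\frac d{dt}\int\zeta\,d\tilde h=\int L\zeta\,d\tilde h+\int E_h\,\partial_v\zeta\,d(f+\tilde h)+\frac1N\Err(\zeta)-\int E^<\partial_v\zeta\,d\tilde\mu_N.\]
We use this in each variable of~\eqref{eq:defE}. The product rule applies because the weights are smooth, $\gamma$ is Lipschitz, and the $\nu_i$ are Lipschitz in time. The last two terms, together with their analogues for $\int\varphi\,d\tilde\mu_N$, produce the last two terms of~\eqref{eq:normal}. We omit them from now on.

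As $L\varphi=0$ and $\int f\,\partial_v\varphi\,dv=0$, the derivative of $\int\varphi\,d\tilde\mu_N$ is
\[\frac12\int K^>_{12}\big(\varphi_1'(v_1)-\varphi_2'(v_2)\big)d\tilde h^{\otimes2}.\]
The derivative of the quadratic part of $\Ec$ is
\[\frac12\int\big(\gamma'_{12}(v_1-v_2)\mathsf b+\gamma_{12}L\mathsf b\big)d\tilde h^{\otimes2}+\int\gamma_{12}K^>_{13}\,\partial_{v_1}\mathsf b\ d(f+\tilde h)(z_1)\,d\tilde h(z_2)\,d\tilde h(z_3).\]
With $\Xi_i:=\frac12\gamma_{12}\gamma_{13}K^>_{i4}\,\partial_{v_i}\mathsf c$, the derivative of the cubic part is
\[\int\Big(\gamma_{12}\gamma'_{13}(v_1-v_3)\mathsf c+\frac12\gamma_{12}\gamma_{13}L\mathsf c\Big)d\tilde h^{\otimes3}+\sum_{i=1}^3\int\Xi_i\ d(f+\tilde h)(z_i)\prod_{j\le4,\,j\ne i}d\tilde h(z_j).\]
We add these expressions and insert~\eqref{eq:idb} and~\eqref{eq:idc}. Since $\mathsf e$ is symmetric, the term $-\gamma_{12}\gamma_{13}'\mathsf e$ may be replaced by $\frac16W[\gamma]\mathsf e$. This proves~\eqref{eq:normal}, with $\Psi_4=\sum_i\Xi_i$ and
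\begin{align*}
\Psi_2&=\frac12\Big(J_{12}\big(\varphi_1'(v_1)-\varphi_2'(v_2)\big)-\gamma'_{12}(\varphi_1-\varphi_2)[v_1,v_2]+\gamma_{12}L\mathsf b\Big)+\int\gamma_{01}K^>_{02}\,\partial_{v_0}\mathsf b(z_0,z_1)f(z_0)\,dz_0,\\
\Psi_3&=\frac16W[\gamma]\mathsf e+\gamma_{12}\Big(J_{13}\partial_{v_1}\mathsf b-\gamma_{13}'(\varphi_1-\varphi_3)[v_1,v_1,v_2,v_3]+\frac12\gamma_{13}L\mathsf c\Big)+\sum_{i=1}^3\int\Xi_i\,f(z_i)\,dz_i,
\end{align*}
where the remaining variables in the last sum are relabelled. All the terms are tree kernels.

\step3{Bounds on the kernels}
The divided differences of $\varphi_i-\varphi_j$ that appear are $O(|x_{ij}|)$. Together with $\|k\|_{\Ld^1}\lesssim\delta^{-s}$, this gives~\eqref{eq:Psi34}, and it gives~\eqref{eq:Psi2} for all terms of $\Psi_2$ but the last one. That term equals $\int_\T u(x)K^>(x-x_2)\,dx$ for a function $u$ with $|u(x)|\lesssim(|x-x_1|\vee\delta)^{-s}$ and $|u'(x)|\lesssim|x-x_1|^{-1-s}$. It is thus $O(\delta^{-2s})$. Setting $y:=|x_{12}|$ and using that $K^>$ is odd, it is also bounded by a multiple of
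\[y^{-1-s}\int_{|x-x_2|<y/2}|x-x_2|^{-s}dx+\int_{|x-x_2|\ge y/2}|x-x_1|^{-s}|x-x_2|^{-1-s}dx\lesssim y^{-2s}.\qedhere\]
\end{proof}

\subsection{Estimates under the product law}
In this section the time $t$ is fixed and the particles are independent with law $f^t$. We first control the clusters and the quantities
\[M:=\sum_{i=1}^N(A_i\wedge1),\qquad\Gamma:=\big\||\gamma|\ast\rho_N\big\|_{\Ld^\infty}.\]

\begin{lem}[Clusters]\label{lem:cluster}
We have $\E^t\sum_iA_i\lesssim N^{-\sigma}$. There is a constant $\Gamma_0$ such that, for every fixed $p\ge1$, some $n_0=n_0(p)$, and all large $N$,
\[\E^t[e^{pM}]\lesssim1,\qquad\Pb^t[n_*>n_0]+\Pb^t[\Gamma>\Gamma_0]\lesssim N^{-p}.\]
\end{lem}

\begin{proof}
The first bound follows from $\E^t[a_{12}]\lesssim\delta^{1-s}/N$. For $S\subset[N]$ with $|S|=n\ge2$, set
\[Y_S:=p\,e^{pn}\,\one_{S\text{ is connected}}\sum_{i,j\in S}a_{ij},\]
which depends only on the particles in $S$. Since $e^y-1\le ye^y$, the quantity $e^{pM}$ is at most the product of $1+Y_S$ over all clusters $S$ of size at least two. It is therefore at most the sum of $\prod Y_S$ over all families of disjoint sets $S$. By independence, $\E^t[e^{pM}]\le\exp(\sum_S\E^tY_S)$. If $S$ is connected and $a_{ij}\ne0$, then $S$ has a spanning tree containing the edge $\{i,j\}$. There are $n^{n-2}$ trees on $S$, so that, as $N\delta\to0$,
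\[\sum_S\E^tY_S\lesssim\sum_{n\ge2}\frac{N^n}{n!}\,p\,e^{pn}n^n(C\delta)^{n-2}\frac{\delta^{1-s}}N\lesssim N\delta^{1-s}.\]
The same count gives $\Pb^t[n_*\ge n]\le C_nN(N\delta)^{n-1}$, which is small enough for large $n$ by~\eqref{eq:scales}. Finally, $|\gamma|$ has integral $O(1)$, supremum $O(N^{1/6})$, and Lipschitz constant $O(N^{3/2})$. The bound on $\Gamma$ follows from Hoeffding's inequality on a grid of mesh $N^{-2}$.
\end{proof}

\begin{lem}[Removing the dressing]\label{lem:undress}
For every tree kernel $\Psi$ of $n$ variables,
\[\E^t\Big|N\int\Psi\,d\tilde h^{\otimes n}-N\int\Psi\,dh^{\otimes n}\Big|\lesssim N^{-\sigma}.\]
\end{lem}

\begin{proof}
We replace $\tilde h$ by $h$ in one variable at a time. The spatial marginals of $|h|$, $|\tilde h|$ and $f$ are at most $\rho_N+\rho$. By~\eqref{eq:taylor}, each replacement therefore costs at most a multiple of
\[\frac1N\sum_{i\ne j}g^<_{ij}\int\Pi(x_i,y_2,\ldots,y_m)\prod_{l=2}^md(\rho_N+\rho)(y_l),\]
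where $m\le4$ and $\Pi$ is a product, over the edges of a tree, of factors $|\gamma|$ and of at most one factor $k$. We regard $g^<_{ij}$ as an additional edge of the tree, and we call this edge and the edge $k$ \emph{special}.

Expand the measures $\rho_N$, and group the terms according to which particle labels coincide. Identifying vertices with the same label turns the tree into a connected multigraph. The term vanishes if a special edge becomes a loop, because $i\ne j$ and $k(0)=0$. It also vanishes if the two special edges become parallel, because $g^<k=0$. Otherwise the multigraph has a spanning tree containing the special edges. If $q$ labels are lost in the identification, then exactly $q$ edges lie outside this spanning tree, and each is a factor $|\gamma|\lesssim\delta^{-s}$. Integrating along the spanning tree, the expectation of the group is
\[\lesssim N^{1-q}\,\delta^{-qs}\,\|g^<\|_{\Ld^1}\big(1+\|k\|_{\Ld^1}\big)\lesssim N\delta^{1-2s}=N^{-\sigma}.\qedhere\]
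\end{proof}

For a kernel $\Psi$ on $\D^n$, let $\hat\Psi:=\prod_{l=1}^n(1-\mathrm E_l)\Psi$, where $\mathrm E_l$ integrates the $l$-th variable against $f$. Then
\begin{align}\label{eq:Vstat}
\int\Psi\,dh^{\otimes n}=N^{-n}\sum_{i_1,\ldots,i_n}\hat\Psi(z_{i_1},\ldots,z_{i_n}).
\end{align}
In an even moment of this sum, any term in which some label appears exactly once has zero expectation. Hence, for all $q<\infty$,
\begin{align}\label{eq:bdd}
\Big\|\int\Psi\,dh^{\otimes n}\Big\|_{\Ld^q(\Pb^t)}\le C_{n,q}N^{-n/2}\sup|\Psi|.
\end{align}
For $n=2$ we also use the inequality of Gin\'e, Lata{\l}a and Zinn~\cite[Corollary~3.4]{GLZ}, in the following weakened form. There is a universal constant $C$ such that, if $\|\Psi\|_{\Ld^2(f^{\otimes2})}\le m_2$ and $\sup|\Psi|\le m_\infty$, then for all $y>0$,
\begin{align}\label{eq:GLZ}
\Pb^t\Big[\Big|\frac1N\sum_{i\ne j}\hat\Psi(z_i,z_j)\Big|\ge y\Big]\le C\exp\Big(-\frac1C\min\Big\{\frac y{m_2},\Big(\frac{Ny^2}{m_\infty^2}\Big)^{1/3},\Big(\frac{Ny}{m_\infty}\Big)^{1/2}\Big\}\Big).
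\end{align}
If $m_\infty\lesssim N^{1/3}$ and $y\ge1$, the last two entries of the minimum are $\gtrsim N^{1/9}\sqrt y$.

\begin{lem}[Size of the remaining terms]\label{lem:stat}
We can write $N\sum_{n=2}^4\int\Psi_n\,dh^{\otimes n}=Q+q_N(t)+X$, where $q_N(t)=O(N)$ is deterministic, $|Q|\lesssim N^2$, and, for some $c>0$ and all $y\ge0$,
\[\|(|Q|-y)_+\|_{\Ld^2(\Pb^t)}\lesssim e^{-cy}+N^{-1},\qquad\|X\|_{\Ld^2(\Pb^t)}\lesssim N^{-\sigma}.\]
\end{lem}

\begin{proof}
\step1{The quadratic term}
Let $\Phi:=\Psi_2\one_{|v_1|\vee|v_2|\le N^{1/3}}$, and set
\[Q:=\frac1N\sum_{i\ne j}\hat\Phi(z_i,z_j),\qquad q_N(t):=\int_\D\hat\Psi_2(z,z)f(z)\,dz.\]
By~\eqref{eq:Psi2}, inequality~\eqref{eq:GLZ} applies to $\Phi$ with $m_2\lesssim1$ and $m_\infty\lesssim N^{1/3}$, which gives the bound on $Q$. By orthogonality, the off-diagonal contribution of $\Psi_2-\Phi$ has norm $\lesssim\|\Psi_2-\Phi\|_{\Ld^2(f^{\otimes2})}\lesssim N^{-1}$. The diagonal contribution $\frac1N\sum_i\hat\Psi_2(z_i,z_i)-q_N(t)$ has norm $\lesssim N^{-1/2}\delta^{-2s}$.

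\step2{Reduction for the other terms}
By~\eqref{eq:bdd}, the kernel $\Psi_3-\frac16W[\gamma]\mathsf e$ contributes $O(N^{-1/2}\delta^{-3s})$. It remains to treat $\Psi=W[\gamma]\mathsf e$ and $\Psi=\Xi_i$. We group the terms of~\eqref{eq:Vstat} according to the partition $\pi$ of $\{1,\ldots,n\}$ given by coinciding labels. Let $\hat\Psi_\pi$ be the restriction of $\hat\Psi$ to the corresponding diagonal, viewed as a function of $|\pi|$ variables. In each of these variables, we split it into its mean and its centered part. By orthogonality of this Hoeffding decomposition,
\begin{align}\label{eq:hoeff}
\Big\|N\int\Psi\,dh^{\otimes n}\Big\|_{\Ld^2(\Pb^t)}\lesssim\sum_\pi\sum_{\pi'\subset\pi}N^{1-n+(|\pi|+|\pi'|)/2}\,\|\mathrm E_{\pi'}\hat\Psi_\pi\|_{\Ld^2},
\end{align}
where $\mathrm E_{\pi'}$ integrates the variables of the blocks in $\pi'$, and norms are taken with respect to tensor powers of $f$. The term vanishes if $\pi'$ contains a singleton. We may thus assume $|\pi|+|\pi'|\le n$, and equality means that all blocks are singletons or pairs and that $\pi'$ is the set of pairs.

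\step3{The cubic term}
Since $W[\gamma]=0$ for $d_+<\delta$, Lemma~\ref{lem:W} gives
\[\|W[\gamma]\|_{\Ld^2}^2\lesssim\int_\delta^1\int_0^{y}x^{-2s}y^{-2-2s}\,dx\,dy\lesssim\delta^{-4s}.\]
The partition into singletons thus contributes $O(N^{-1/2}\delta^{-2s})$. For the other partitions we use $|\hat\Psi|\lesssim\delta^{-s}\sum_{i\ne j}k_{ij}+\delta^{-2s}$ and $k(0)=0$. If $|\pi|+|\pi'|\le2$, the contribution is $O(N^{-1}\delta^{-1/2-2s})$. If $|\pi|=2$ and $|\pi'|=1$, every factor $k$ vanishes or is integrated, and the contribution is $O(N^{-1/2}\delta^{-2s})$.

\step4{The quartic term}
Let $\Psi=\Xi_i$. The partition into singletons contributes $O(N^{-1}\|k\|_{\Ld^2})$. In general we have $|\hat\Psi|\lesssim\delta^{-2s}k_{i4}+\delta^{-3s}$, so the terms with $|\pi|+|\pi'|\le3$ contribute $O(N^{-3/2}\delta^{-1/2-3s})$. In the remaining terms, one or two pairs are integrated, and the prefactor is $N^{-1}$. If $i$ or $4$ belongs to such a pair, then $|\mathrm E_{\pi'}\hat\Psi_\pi|\lesssim\delta^{-3s}$. Otherwise the pair is $\{1,2,3\}\setminus i$. At least one edge $\gamma$ joins it to $i$, and that factor is integrated. Hence $|\mathrm E_{\pi'}\hat\Psi_\pi|\lesssim\delta^{-s}k_{i4}+\delta^{-3s}$, and the contribution is $O(N^{-1}\delta^{-1/2-2s})$.

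By~\eqref{eq:scales}, all the errors found in Steps~1--4 are $O(N^{-\sigma})$.
\end{proof}

We finally estimate the modulated energy itself, after subtracting its divergent self-energy:
\[\Cc:=N\Ec(\tilde h)-e_N(t),\qquad e_N(t):=\frac12\Big(\gamma(0)\int_\D\mathsf b(z,z)f(z)\,dz-\int_{\D^2}\gamma_{12}\mathsf b\,f^{\otimes2}\Big).\]

\begin{lem}[Size of the modulated energy]\label{lem:tail}
For every $p\ge1$, if $r$ is small enough depending on $p$, then $\Pb^t[|\Cc|\ge y]\lesssim e^{-py}+N^{-p}$ for all $y\ge0$.
\end{lem}

\begin{proof}
On the event $\Gamma\le\Gamma_0$, replacing $\tilde h$ by $h$ in one variable at a time and using both bounds in~\eqref{eq:taylor}, we get $N|\Ec(\tilde h)-\Ec(h)|\lesssim M$. This difference has the required tail by Lemma~\ref{lem:cluster}.

By~\eqref{eq:Vstat}, the quantity $N\Ec(h)-e_N(t)$ is the sum of an off-diagonal quadratic term, a centered diagonal term, and a cubic term. By~\eqref{eq:bdd}, the last two are $O(N^{-1/2}\delta^{-2s})=O(N^{-1/6})$ in every $\Ld^q(\Pb^t)$, so they exceed $1$ with probability $O(N^{-p})$. To the first one we apply~\eqref{eq:GLZ}, with $m_\infty\lesssim N^{1/6}$ and $m_2\le Cr^{1/2-s}$, where $C$ does not depend on $r$. It remains to take $r$ small.
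\end{proof}

\subsection{Construction of the approximate solution}\label{sec:G}

\begin{proof}[Proof of Proposition~\ref{prop:G}]
Let $p\ge8$ be a constant depending only on $s$, to be fixed in Step~3. Choose $n_0$ and $r$ as in Lemmas~\ref{lem:cluster} and~\ref{lem:tail}. Set $y_N:=\frac\sigma4\log N$, and
\[\bar\Cc:=(-y_N)\vee(\Cc\wedge y_N),\qquad G:=\exp\Big(-N\int_\D\varphi\,d\tilde\mu_N-\bar\Cc\Big).\]
We shall multiply $G$ by a harmless deterministic factor in Step~4.

\step1{Comparison with the product law}
We have $w=e^{\Delta-\bar\Cc}$, with
\[\Delta:=\sum_i\Big(\varphi_i(v_i)-\int_\R\varphi_i\,d\nu_i\Big).\]
By~\eqref{eq:taylor}, the $i$-th term is $O(A_i)$. By Jensen's inequality for $H$, it is also at most $2\sup|\varphi-H|$. Thus
\[-C\sum_iA_i\le\Delta\le CM.\]
Lemma~\ref{lem:tail} and $|\bar\Cc|\le y_N$ give $\E^t[e^{7|\bar\Cc|}]\lesssim1$. By Lemma~\ref{lem:cluster} and the inequalities of H\"older and Jensen, we deduce
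\begin{align}\label{eq:w}
\|w\|_{\Ld^6(\Pb^t)}\lesssim1,\qquad\E^t[w]\ge\exp\big(\E^t[\Delta-\bar\Cc]\big)\gtrsim1.
\end{align}
As $\Pb^0[\Delta<-1]\lesssim N^{-\sigma}$ by Markov's inequality, Lemma~\ref{lem:tail} also gives the second bound in~\eqref{eq:G2}.

\step2{The defect on a good event}
Along a trajectory, $\log G$ is Lipschitz in time, and almost everywhere
\[-\frac d{dt}\log G=N\frac d{dt}\int\varphi\,d\tilde\mu_N+\one_{|\Cc|<y_N}\frac{d\Cc}{dt}.\]
The right-hand side is a function of $(t,Z^t)$. We write it as $Q+c_N(t)+\Rc$, where $Q$ is given by Lemma~\ref{lem:stat} and $c_N:=q_N-\partial_te_N$. This defines $\Rc$. Consider the event
\[\Gc:=\{n_*\le n_0,\ \Gamma\le\Gamma_0,\ \Delta\le y_N,\ |\Cc|<y_N\}.\]
By Lemmas~\ref{lem:cluster} and~\ref{lem:tail}, $\Pb^t[\Gc^c]\lesssim N^{-p\sigma/4}$. We claim that
\begin{align}\label{eq:good}
\E^t[|\Rc|\one_\Gc]\lesssim N^{-\sigma}.
\end{align}
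In view of Lemmas~\ref{lem:undress} and~\ref{lem:stat}, only the last two terms of~\eqref{eq:normal} remain to be estimated. On $\Gc$, the bound on $\Gamma$ shows that $\psi=\varphi+\Ec'(\tilde h)$ satisfies
\[|\partial_v\psi|\lesssim1+|v|,\qquad|\partial_v^3\psi|\lesssim1,\qquad|\partial_x\partial_v\psi(x,v)|\lesssim\ell(x):=\delta^{-s}+k\ast\rho_N(x).\]
The last term of~\eqref{eq:normal} is therefore $\lesssim\delta^{1-s}\sum_i(1+|v_i|+\sqrt{A_i})$, which has expectation $O(N\delta^{1-s})$.

We turn to $\Err(\psi)$. On $\Gc$, an arc of length less than $\delta$ contains at most $n_0$ particles, whence
\[|U_j|\lesssim\frac1N\sum_{m\ge1}(m\delta)^{-1-s}\lesssim\frac1N\delta^{-1-s}.\]
For $i\sim j$, we bound $\|\psi_i'-\psi_j'\|_{\Ld^\infty}$ by integrating $\ell$ along a path of edges in the cluster. As clusters have bounded size, \eqref{eq:Err} gives on $\Gc$
\[|\Err(\psi)|\lesssim\frac1N\sum_{i\ne j}\one_{|x_{ij}|<\delta}\,|x_{ij}|^{-s}\Big(\ell(x_i)+\frac1{|x_{ij}|}\int_{[x_i,x_j]}\ell\Big)+\frac1{N^2}\sum_{|I|=3}|W[g^<](x_I)|.\]
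If $|x_{ij}|<\delta$ and $x\in[x_i,x_j]$, the particles $i$ and $j$ do not contribute to $\ell(x)$. Its expectation conditional on $x_i,x_j$ is thus $O(\delta^{-s})$, and the first sum has expectation $O(N\delta^{1-2s})$. Since $W[g^<]=0$ for $d_+\ge2\delta$, Lemma~\ref{lem:W} bounds the expectation of the second sum by a multiple of
\[N\int_0^{2\delta}\int_0^yx^{-s}y^{-1-s}\,dx\,dy\lesssim N\delta^{1-2s}.\]
This proves~\eqref{eq:good}.

\step3{The defect outside the good event}
For an arbitrary configuration, we bound $\gamma$, $\gamma'$ and $K^>$ by their suprema, and $n_*$ by $N$. Lemma~\ref{lem:dress}, applied separately to $\varphi$ and to $\Ec'(\tilde h)$, then gives
\[|\Rc|\lesssim N^{C_1}\Big(1+\sum_i|v_i|+\sum_{i\ne j}|x_{ij}|^{-s}+\sum_{|I|=3}|W[g^<](x_I)|\Big),\]
with an absolute exponent $C_1$. Here we used $|\kappa_{ij}||x_{ij}|\lesssim|x_{ij}|^{-s}$, $\int|u|\,d\nu_i(u)\le|v_i|+\sqrt{A_i}$, and $|Q|+|c_N|\lesssim N^2$. By Lemma~\ref{lem:W} and $s<1/6$, the kernel $W[g^<]$ is bounded in $\Ld^{3/2}(\T^3)$. Hence $\|\Rc\|_{\Ld^{3/2}(\Pb^t)}\lesssim N^{C_1+3}$. Since $w\le N^{\sigma/2}$ on $\Gc$, H\"older's inequality, \eqref{eq:w} and~\eqref{eq:good} yield
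\[\int|\Rc|\,G\le N^{\sigma/2}\,\E^t[|\Rc|\one_\Gc]+\|w\|_{\Ld^6(\Pb^t)}\|\Rc\|_{\Ld^{3/2}(\Pb^t)}\Pb^t[\Gc^c]^{1/6}\lesssim N^{-\sigma/2},\]
provided that $p\ge24(C_1+4)/\sigma$. This is the second bound in~\eqref{eq:G1}. The first one follows from Lemma~\ref{lem:stat}, \eqref{eq:w} and the Cauchy--Schwarz inequality.

\step4{Removing the deterministic drift}
So far~\eqref{eq:dG} holds with the additional term $c_N(t)$, which need not be computed. Let $m(t):=\int G^t$. By Liouville's theorem, $m(t)=\int G^t(Z^t)\,dZ^0$. The bounds~\eqref{eq:G1} and Fubini's theorem then show that $m$ is absolutely continuous, with
\[\partial_tm+c_Nm=-\int(Q+\Rc)\,G=O(1).\]
By~\eqref{eq:w}, $m$ is bounded above and below by positive constants. Dividing by $m$ and integrating, we find $\int_0^tc_N=O(1)$. Replacing $G^t$ by $G^t\exp(\int_0^tc_N)$ gives~\eqref{eq:dG} and preserves~\eqref{eq:G1}--\eqref{eq:G2}.
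\end{proof}

\subsection{Gronwall argument and conclusion}\label{sec:gronwall}
The defect $\Rc$ is only small in $\Ld^1$, so we run the Gronwall argument along trajectories, up to a stopping time.

\begin{proof}[Proof of Theorem~\ref{th:main}]
\step1{Proof of~\eqref{eq:main}}
Let $c$ be as in Proposition~\ref{prop:G}, where we may assume $c\le1/2$. Let $Z^0$ have law $(f^0)^{\otimes N}$, and set
\[\Lambda(t):=\log\frac{F_N^t(Z^t)}{G^t(Z^t)}.\]
The numerator is constant in time by Liouville's theorem, so $\partial_t\Lambda=Q+\Rc$. Given $y\ge1$, set $Y(t):=ye^{2t/c}$, and let $\tau$ be the first time in $[0,T]$ at which $\Lambda\ge Y$, with $\tau=\infty$ if there is none. For every function $\zeta\ge0$ on $\D^N$,
\begin{align}\label{eq:compare}
\E\big[\one_{t<\tau}\,\zeta(Z^t)\big]\le e^{Y(t)}\int\zeta\,G^t.
\end{align}
If $\Lambda(0)\le y/2$ and $\tau\le T$, then $\Lambda-Y$ increases by at least $1/2$ on $[0,\tau]$, so that
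\[\int_0^\tau\Big(\big(|Q^t(Z^t)|-\tfrac2cY(t)\big)_++|\Rc^t(Z^t)|\Big)dt\ge\frac12.\]
Markov's inequality, together with~\eqref{eq:compare}, \eqref{eq:G1} and~\eqref{eq:G2}, therefore gives
\[\Pb[\tau\le T]\lesssim e^{-y}+N^{-c}+\int_0^Te^{Y(t)}\big(e^{-2Y(t)}+N^{-c}\big)dt\lesssim e^{-y}+e^{Y(T)}N^{-c}.\]
Let $\eta:=(f^t)^{\otimes N}(B)+1/N$, which we may assume to be small. Using~\eqref{eq:compare} with $\zeta=\one_B$, the Cauchy--Schwarz inequality and~\eqref{eq:G2}, we obtain
\[F_N^t(B)\le\Pb[\tau\le T]+e^{Y(T)}\int_BG^t\lesssim e^{-y}+e^{Y(T)}\eta^c.\]
Choosing $y$ such that $Y(T)=\frac c2\log\frac1\eta$ proves~\eqref{eq:main}, with $\theta=\frac c2e^{-2T/c}$.

\step2{Proof of~\eqref{eq:rate} and~\eqref{eq:chaos}}
By Hoeffding's inequality, the event in~\eqref{eq:rate} has probability at most $2e^{-y^2/2}$ under the product law, so~\eqref{eq:rate} follows from~\eqref{eq:main}.

Next, let $u:=F_N^t/(f^t)^{\otimes N}$. Markov's inequality and~\eqref{eq:main} give $F_N^t(u>e^y)\lesssim e^{-\theta y}$ for $0\le y\le\log N$. Let $F'$ be the law $F_N^t$ conditioned on $\{u\le N\}$. It is exchangeable, it satisfies $\|F'-F_N^t\|_{\Ld^1}\lesssim N^{-\theta}$, and its relative entropy with respect to $(f^t)^{\otimes N}$ is at most
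\[\log2+2\int_0^{\log N}F_N^t(u>e^y)\,dy\lesssim1.\]
By superadditivity of the relative entropy with respect to a product measure, the $m$-th marginal of $F'$ has relative entropy $O(m/N)$ with respect to $(f^t)^{\otimes m}$. Pinsker's inequality then gives~\eqref{eq:chaos}.
\end{proof}

\end{document}
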